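\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\db}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}
\title{\bf Poisson geometry of Fano manifolds:\\ a linear bound in Bondal's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

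\begin{abstract}\noindent
We prove that, for every holomorphic Poisson structure on a Fano manifold $X$ and every $k$ with $2k<\dim X$, the locus where the rank is at most $2k$ has dimension at least $k+1$. A corresponding bound holds inside every Poisson subvariety, and for every projective variety whose homogeneous coordinate ring is a graded Poisson algebra. Bondal's conjecture predicts the value $2k+1$. We reach it under additional assumptions, but not in general. The proof combines a homogeneous lift of the Poisson structure to a principal $\C^\times$-bundle with a construction of integrable forms on transcendental leaves.
\end{abstract}

\tableofcontents

\section{Introduction}
A holomorphic Poisson structure $\pi$ on a complex manifold $X$ determines an increasing chain of closed subvarieties,
$$D_{2k}=\{x\in X:\ \operatorname{rank}\pi_x\le 2k\},\qquad k=0,1,2,\dots,$$
called its \emph{degeneracy loci}. For an arbitrary bivector field one expects $D_{2k}$ to be empty as soon as $\dim X$ is large compared with $k$. Bondal \cite{Bo} conjectured that Poisson structures on Fano manifolds behave very differently, namely that
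\begin{equation}\label{bondal}
\dim D_{2k}\ge 2k+1\qquad\text{whenever}\quad 2k<\dim X .
\end{equation}
Here the dimension of a variety is the largest dimension of a component, and $\dim\emptyset=-1$.

The first results are due to Polishchuk \cite{Po}, who treated the locus where the rank first drops by means of Bott's vanishing theorem (see also \cite{Be}). This covers $\dim X\le3$. Gualtieri and Pym \cite{GP} obtained the two top loci in even dimensions, hence all fourfolds. Recently Druel, Pereira, Pym, and Touzet \cite{DPPT2} obtained the submaximal locus in odd dimensions, hence all fivefolds, and Aza \cite{Az} showed that the predicted dimensions occur for at least half of the loci involved. We have found no lower bound in the literature that applies to a prescribed $k$ in all dimensions. The difficulty is that the lower loci are singular, their leaves are usually not algebraic, and leaves of intermediate dimensions need not exist.

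Our first step has a parallel in contact geometry. Grabowska and Grabowski \cite{GG} replace a structure with values in a line bundle by a homogeneous structure on the associated principal bundle. Sections become homogeneous functions, constructions are carried out on the principal bundle, and the results are divided by the group action. We work similarly with the bundle of volume forms of $X$. The homogeneous Poisson structure on that bundle is known \cite{Po}. Its use here is to exhibit $\pi$ as the reduction of a quadratic bivector field on a vector space. Every Poisson subvariety of $X$, however singular, then inherits a cohomological identity from a projective space.

In this paper we prove (Theorem \ref{main}) that
\begin{equation}\label{linear}
\dim (X'\cap D_{2k})\ge\min\{k+1,\dim X'\}
\end{equation}
for every irreducible Poisson subvariety $X'$ of a Fano manifold $X$, and for every $k\ge0$. In particular, $\dim D_{2k}\ge k+1$ in the whole range of (\ref{bondal}). We do not prove the full conjecture. The possible loss is bounded by the nullity of the symplectic form on the algebraic part of the leaves, and (\ref{bondal}) follows when this nullity is zero (Theorem \ref{pairs} and Corollary \ref{full}).

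Section \ref{s2} describes the homogeneous lift, and Section \ref{s3} derives the cohomological identity. Section \ref{s4} introduces the algebraic part of the symplectic foliation and treats the case in which it is large. In Section \ref{s5} we construct integrable forms of arbitrarily small weight on general leaves. Section \ref{s6} shows that such forms cannot exist if the degeneracy locus is too small. The main results, and an account of the earlier ideas that we use, are in Section \ref{s7}.

\section{Poisson structures and $\C^\times$-principal bundles}\label{s2}
Let $(X,\pi)$ be a holomorphic Poisson manifold, and let $K_X^\times$ be the complement of the zero section in the canonical bundle. It is a principal $\C^\times$-bundle, and sections of $K_X^{-d}$ are the functions on it that are homogeneous of degree $d$. A local volume form $\mu$ gives a fibre coordinate $\tau$. It also gives the \emph{modular vector field} $\zeta_\mu(g)=\operatorname{div}_\mu\{g,\cdot\}$, which is a derivation of the bracket \cite{We}.

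\begin{proposition}\label{lift}
The bracket of $X$, extended by $\{g,\tau\}=-\tau\,\zeta_\mu(g)$, defines a $\C^\times$-invariant Poisson structure on $K_X^\times$.
\end{proposition}
\begin{proof}
The Jacobi identity holds because $\zeta_\mu$ is a derivation of the bracket. If $\mu'=h\mu$, then $\tau'=\tau/h$ and $\zeta_{\mu'}(g)=\zeta_\mu(g)+\{g,\log h\}$. Hence $\{g,\log\tau'\}=-\zeta_{\mu'}(g)$, and the local structures agree.
\end{proof}

\begin{definition}
A \emph{polarized Poisson variety} is an irreducible projective variety $X\subset\PP^N$ with a Poisson bracket on its homogeneous coordinate ring $R$ such that $\{R_i,R_j\}\subset R_{i+j}$.
\end{definition}
Such a bracket preserves fractions of degree zero, so it makes $X$ a Poisson variety.

\begin{proposition}\label{ambient}
Every Poisson structure on a Fano manifold comes from a polarized Poisson variety. The bracket of a polarized Poisson variety $X\subset\PP^N$ is induced by a holomorphic bivector field on $\PP^N$.
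\end{proposition}
\begin{proof}
By Proposition \ref{lift}, $\bigoplus_dH^0(X,K_X^{-d})$ is a graded Poisson algebra. If $X$ is Fano, a suitable Veronese subalgebra is the homogeneous coordinate ring of an embedding.

For the second claim, lift the brackets $\{z_i,z_j\}\in R_2$ of the coordinates to quadratic polynomials $\Pi_{ij}=-\Pi_{ji}$. The bivector field $\sum_{i<j}\Pi_{ij}\partial_i\wedge\partial_j$ on $\C^{N+1}\setminus\{0\}$ is $\C^\times$-invariant. Its projection to $\PP^N$ induces the given bracket on $X$.
\end{proof}
We denote this bivector field again by $\pi$. It need not satisfy the Jacobi identity outside $X$. The loci $D_{2k}\subset X$ are defined by its rank.

\begin{example}
Let $\{z_i,z_j\}=\lambda_{ij}z_iz_j$ with a general skew matrix $(\lambda_{ij})$. On a torus orbit of dimension $d$ in $\PP^N$ the rank is $2\lfloor d/2\rfloor$. Thus $\dim D_{2k}=2k+1$ for $2k<N$, and no bound larger than (\ref{bondal}) is possible.
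\end{example}

\subsection{Regular pairs}
A \emph{Poisson subvariety} is a reduced closed subvariety whose ideal sheaf is a Poisson ideal. The irreducible components, the singular locus, and the degeneracy loci of a Poisson variety are Poisson subvarieties (\cite{Po}; see also \cite[Section 3]{GP}).

\begin{definition}
A \emph{regular pair} of rank $p=2m>0$ consists of an irreducible Poisson subvariety $Y$ of a polarized Poisson variety and a proper closed subvariety $S\subset Y$, such that $Y^\circ=Y\setminus S$ is smooth and $\pi$ has constant rank $p$ on $Y^\circ$.
\end{definition}

\begin{proposition}\label{minimal}
If an irreducible Poisson subvariety $X'$ is not contained in $D_{2k}$, then there is $Y\subset X'$ such that $(Y,Y\cap D_{2k})$ is a regular pair of rank at least $2k+2$.
\end{proposition}
\begin{proof}
Choose $Y$ minimal among the irreducible Poisson subvarieties of $X'$ not contained in $D_{2k}$. The components of $\Sing Y$, and of the locus where the rank on $Y$ is not maximal, are smaller Poisson subvarieties. They therefore lie in $D_{2k}$.
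\end{proof}

In Sections \ref{s3}--\ref{s6} we fix a regular pair $(Y,S)$. The image of $\pi$ is a regular foliation $F\subset TY^\circ$ of rank $p$, with symplectic leaves. We put $q=\dim Y-p$. The Fubini--Study form $\Theta=\ii\partial\db\log|z|^2$ is used to measure all tensors on $\PP^N$ and its submanifolds.

\section{The Fubini--Study class along the leaves}\label{s3}
\begin{proposition}\label{exact}
Let $m<j\le p$ and $\dim S\le j-2$. There are smooth forms $\beta$ and $\gamma$ on $\PP^N$, of types $(j,j-1)$ and $(j,j)$, such that
\begin{equation}\label{decomp}
\Theta^j=\gamma+\db\beta ,
\end{equation}
and at every point of $Y^\circ$ the form $\gamma$ is a sum of terms $\xi\wedge\bar\xi'$, where $\xi,\xi'$ have type $(j,0)$ and $\xi$ vanishes on $F$.
\end{proposition}
\begin{proof}
We work with algebraic sheaves on $\PP^N$. Let $\mathcal E$ be the direct image of $\Lambda^jF^*$ from $Y^\circ$. Let $\cI$ and $\cQ$ be the kernel and the image of the restriction map $\Omega^j\to\mathcal E$.

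Since $\pi\in\Lambda^2F$ along $Y^\circ$, the contraction $\iota_\pi:\Omega^j\to\Omega^{j-2}$ commutes with restriction to $F$. As $j>m$, symplectic linear algebra shows that $\iota_\pi:\Lambda^jF^*\to\Lambda^{j-2}F^*$ is injective. It has a left inverse that is equivariant under the symplectic group, and this is a morphism of vector bundles on $Y^\circ$. Restriction followed by this left inverse gives a map $\Omega^{j-2}\to\mathcal E$, whose composition with $\iota_\pi$ is the restriction map $\Omega^j\to\mathcal E$. Its image $\cK$ is a coherent sheaf containing $\cQ$.

The quotient $\cK/\cQ$ is supported on $S$, so $H^{j-1}(\cK/\cQ)=0$. Hence $H^j(\cQ)\to H^j(\cK)$ is injective. The composition
$$H^j(\PP^N,\Omega^j)\longrightarrow H^j(\cQ)\longrightarrow H^j(\cK)$$
factors through $H^j(\PP^N,\Omega^{j-2})=0$. So the first arrow is zero, and the class of $\Theta^j$ is represented by a \v Cech cocycle with values in $\cI$. A partition of unity turns this cocycle into a Dolbeault representative $\gamma$ of the required form.
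\end{proof}

\section{The algebraic part of the symplectic foliation}\label{s4}
Every algebraic foliation is the pull-back of a purely transcendental one \cite[Section 2]{LPT}. For $F$ this means that there are a smooth projective variety $B$, a dominant rational map $f:Y\dashrightarrow B$ with irreducible general fibres, and a foliation $\cG$ on $B$ with the following properties. First, $F=f^{-1}\cG$. Second, some countable union $T$ of proper subvarieties of $B$ contains $\Sing\cG$ and all irreducible subvarieties of positive dimension that are tangent to $\cG$.

A divisorial valuation restricts to a trivial or divisorial valuation on a subfield. So, after blowing up $B$, we may assume that $f$ maps no divisor of $Y^\circ$ into a subset of codimension at least two. We also fix dense Zariski open sets $Y^*\subset Y^\circ$ and $B^*\subset B\setminus\Sing\cG$ such that $f:Y^*\to B^*$ is a surjective submersion with connected fibres.

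The subbundle $A=\ker df$ of $F|_{Y^*}$ is the \emph{algebraic part} of $F$. At a general point we put
$$r=\dim A,\qquad b=p-r,\qquad a=\dim(A\cap A^\perp),$$
where $A^\perp$ is the symplectic orthogonal in $F$. The foliation $\cG$ has rank $b$ and codimension $q$. We have $a\le\min\{r,b\}\le m$, and $a=m$ forces $r=m$.

\begin{proposition}\label{bott}
If $m\le r<p$, then $\dim S\ge r$.
\end{proposition}
\begin{proof}
Suppose that $\dim S\le r-1$, and take the decomposition (\ref{decomp}) with $j=r+1$. Since $\dim B=q+b\ge q+1$, there is a smooth locally closed subvariety $B'\subset B^*$ of dimension $q+1$. Let $V\subset(\PP^N)^{q+1}$ be the fibre product over $B'$ of $q+1$ copies of $f^{-1}(B')\cap Y^*$, with projections $\mathrm{pr}_0,\dots,\mathrm{pr}_q$. Its dimension is $(q+1)(r+1)$. Stokes' theorem on the closure of $V$ gives
\begin{equation}\label{fibre}
\int_V\bigwedge_{i=0}^q\mathrm{pr}_i^*\Theta^{r+1}=\int_V\bigwedge_{i=0}^q\mathrm{pr}_i^*\gamma .
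\end{equation}
Locally, $\mathrm{pr}_i^*\Theta$ dominates a positive multiple of $\Omega_{B'}+\Omega_i$, where $\Omega_{B'}$ and $\Omega_i$ are the Euclidean forms in coordinates on $B'$ and on the $i$-th fibre. The left integrand therefore dominates a positive multiple of $\Omega_{B'}^{q+1}\wedge\bigwedge_i\Omega_i^r$, and the left side is positive.

On the other hand, a form on $T_yY$ that vanishes on $F$ lies in the ideal generated by the conormal space of $F$. Over $Y^*$ this space is the pull-back of the conormal space of $\cG$. At a point of $V$, all $q+1$ forms $\mathrm{pr}_i^*\gamma$ thus lie in the ideal generated by the same $q$ covectors. Their product is zero, which contradicts (\ref{fibre}).
\end{proof}

\section{Integrable forms on the leaves}\label{s5}
We first work on $B$, assuming $b\ge1$. Let $H$ be a very ample line bundle with a Fubini--Study metric of curvature $\Theta_B$. Let $K$ be the canonical line bundle of $\cG$, with a smooth Hermitian metric. On a leaf of $\cG$ in $B\setminus\Sing\cG$, the bundle $K$ is the canonical bundle, and its metric defines a volume form $dV$. We use two known results.
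\begin{itemize}
\item[(CP)] A foliation on a projective manifold whose canonical class is not pseudo-effective has an algebraically integrable subfoliation of positive rank \cite{CP}. Hence $K$ is pseudo-effective.
\item[(D)] Let $\Gamma$ be a $b$-dimensional manifold that admits a complete K\"ahler metric, and let $\Theta_B$ be any K\"ahler form on it. Let $E$ be a line bundle with a singular metric of curvature at least $c\Theta_B$, $c>0$. Then every square integrable $\db$-closed $E$-valued $(b,1)$-form is $\db v$ for a square integrable $(b,0)$-form $v$ \cite[Th\'eor\`eme 5.1]{De1}.
\end{itemize}
The manifold $B\setminus\Sing\cG$ admits a complete K\"ahler metric \cite[Th\'eor\`eme 1.5]{De1}. Its restriction to a leaf is complete, so (D) applies to the leaves.

By (CP), the class $iK+\frac12H$ is big for every $i\ge0$. Choose a nonzero section $s_i$ of a positive integral multiple $n_i(iK+\frac12H)$, and a nonzero section $s_*$ of $\ell_0H-K$ for some $\ell_0>0$. We add their divisors to $T$ and call the points outside $T$ \emph{good}. If an irreducible analytic set contains a good point, then its good points are dense in it. Fix a leaf $\Gamma$ of $\cG$ that contains a good point.

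\subsection{Weights with an isolated pole}
An \emph{$\eta$-weight} is a finite sum
$$\varphi=\sum_i c_i\log\sum_l|s_{il}|^2,\qquad s_{il}\in H^0(B,d_iH),\quad c_i>0,\quad\sum_i c_id_i\le\eta,$$
that is not identically $-\infty$ on $\Gamma$. It is bounded above, and $\ii\partial\db\varphi\ge-\eta\Theta_B$. Let $\cN(\varphi)$ be the analytic subset of $\Gamma$ where $e^{-\varphi}|_\Gamma$ is not locally integrable.

\begin{lemma}\label{pole}
For every $\eta>0$ and every nonempty open $U\subset\Gamma$, there is an $\eta$-weight $\varphi$ such that $\cN(\varphi)$ has an isolated point in $U$.
\end{lemma}
\begin{proof}
Put $\eta'=\eta/(\dim B+1)$. Let $Z\subset U$ be a connected locally closed submanifold of dimension $e\ge1$, and let $x\in Z$ be good. The Zariski closure $\bar Z\subset B$ is irreducible. It has dimension greater than $e$, since otherwise it would be tangent to $\cG$ and so contained in $T$.

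For large $d$, the restrictions to $\bar Z$ of the sections of $dH$ form a space of dimension at least $c\,d^{e+1}$, with $c>0$. Vanishing on $Z$ to order $\rho$ at $x$ imposes at most $\rho^e$ conditions. Hence there are a large $d$ and $s\in H^0(B,dH)$, not identically zero on $\bar Z$, such that $s|_Z$ vanishes at $x$ to order at least $\rho$, where
\begin{equation}\label{order}
\rho\eta'/d>e .
\end{equation}
Let $t_1,t_2,\dots$ be finitely many sections of $dH$ with common zero set $\bar Z$. The function
$$\psi_{Z,x}=\frac{\eta'}{d}\log\Big(|s|^2+\sum_l|t_l|^2\Big)$$
is an $\eta'$-weight. It is locally bounded outside $\bar Z\cap\{s=0\}$.

Start with an open subset $Z$ of $U$. By (\ref{order}), the set $\cN(\psi_{Z,x})$ contains the good point $x$.

Suppose now that a weight $\varphi$ has been constructed, and that a good point of $U$ is a non-isolated point of $\cN(\varphi)$. Let $Z$ be the smooth part of a local component through it, of dimension $e\ge1$. Take a local log resolution of the ideals that define $\varphi|_\Gamma$, and move to a good point $x\in Z$ that is general with respect to this resolution. Then $\cN(\varphi)=Z$ near $x$. Let $t\in(0,1]$ be the integrability threshold of $\varphi$ at $x$, so that $e^{-t'\varphi}$ is integrable near $x$ for $t'<t$.

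Since $x$ is general, this threshold is attained on a divisor $E$ of the resolution that dominates $Z$. Moreover, there is a point of $E$ over $x$ that lies on no other divisor of the resolution and at which $E\to Z$ is a submersion. Choose coordinates $(w_0,w',w'')$ centred there, with $E=\{w_0=0\}$ and with $w'\in\C^e$ restricting on $E$ to the pull-back of coordinates on $Z$. The pull-back of $e^{-t'\varphi}dV$ has density comparable to $|w_0|^{-2+2\kappa}$, where $\kappa>0$ tends to zero as $t'\to t$. Also,
$$|s|+\sum_l|t_l|\le C\big(|w_0|+|w'|^\rho\big).$$
Put $\varphi'=t'\varphi+\psi_{Z,x}$. Integrating the pull-back of $e^{-\varphi'}dV$ over $|w_0|\le|w'|^\rho$ gives at least a positive multiple of $|w'|^{2\rho\kappa-2\rho\eta'/d}$. By (\ref{order}), this is not integrable in $w'$ when $t'$ is close to $t$. Hence, near $x$,
$$x\in\cN(\varphi')\subset\bar Z\cap\{s=0\}.$$
Every local component of $\cN(\varphi')$ at $x$ therefore has a Zariski closure of smaller dimension than $\bar Z$. After at most $\dim B$ such steps we reach an isolated point. Each step adds at most $\eta'$ to the weight.
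\end{proof}

\subsection{Pluricanonical forms}
\begin{proposition}\label{pluri}
For every $\ve_0>0$ there are positive integers $M,\ell$ with $\ell/M<\ve_0$, and a nonzero holomorphic section $u$ of $MK+\ell H$ on $\Gamma$, such that
$$\int_\Gamma|u|^{2/M}dV<\infty .$$
\end{proposition}
\begin{proof}
Fix integers $J,n\ge2$ and put $\delta=1/n$. We construct nonzero sections $u_i\in H^0(\Gamma,iK+H)$ with
\begin{equation}\label{step}
\int_\Gamma|u_{i+1}|^2|u_i|^{-2+2\delta}dV<\infty .
\end{equation}
For $u_0$ take the restriction of a global section of $H$. Given $u_i$, choose an open set $U\subset\Gamma$ on which $u_i$ and $s_i$ have no zeros. Lemma \ref{pole} gives a $(\delta/4)$-weight $\varphi$ and an isolated point $x\in U$ of $\cN(\varphi)$. Multiply the smooth metric of $iK+H$ by $e^{-\Phi}$, where
$$\Phi=(1-\delta)\log|u_i|^2+\frac{\delta}{n_i}\log|s_i|^2+\varphi .$$
The new metric has curvature at least $(\delta/4)\Theta_B$.

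Let $g$ be a smooth section of $(i+1)K+H$, supported in a small neighbourhood of $x$, and holomorphic and nonzero near $x$. Then $\db g$ is square integrable for the new metric. By (D), $\db g=\db v$ with $\int|v|^2e^{-\Phi}dV<\infty$. The section $v$ is holomorphic near $x$, so this forces $v(x)=0$. Thus $u_{i+1}=g-v$ is holomorphic and nonzero. It satisfies (\ref{step}), because $\log|s_i|^2$ and $\varphi$ are bounded above.

By H\"older's inequality, the geometric mean of the integrands in (\ref{step}), for $0\le i<J$, is integrable. As $u_0$ is bounded, we obtain
$$\int_\Gamma\big|u_J^{\,n}u_1\cdots u_{J-1}\big|^{2/(nJ)}dV<\infty .$$
Put $h=J(J-1)/2$ and $u=s_*^{\,h}\,u_J^{\,n}u_1\cdots u_{J-1}$. This section has the required integrability, with $M=nJ$ and $\ell=n+J-1+h\ell_0$. Since $\ell/M\to1/J$ as $n\to\infty$, it suffices to take first $J$ and then $n$ large.
\end{proof}

\subsection{Contraction with the Poisson structure}
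We now return to $Y$, and allow $b=0$.

\begin{definition}
Let $\Lambda\subset Y^\circ$ be a leaf of $F$ and let $\ve\ge0$. An \emph{$(a,\ve)$-density} on $\Lambda$ is a nonzero $(a,a)$-form $\Xi$ with $\int_\Lambda\Xi\wedge\Theta^{p-a}<\infty$ that is locally of the form
\begin{equation}\label{density}
\Xi=\ii^{a^2}|g|^{2c}e^{-\ve\phi}\,\nu\wedge\bar\nu .
\end{equation}
Here $g$ is a holomorphic function, $\nu$ is a holomorphic $a$-form, $c>0$, and $\phi$ is a smooth real function with $\ii\partial\db\phi=\Theta$.
\end{definition}

We shall repeatedly use the following fact: for a form $v$ of type $(d,0)$ on $\Lambda$, the form $\ii^{d^2}v\wedge\bar v\wedge\Theta^{p-d}$ is a fixed positive multiple of $|v|^2\Theta^p$.

\begin{proposition}\label{exist}
There is a leaf of $F$ that carries $(a,\ve)$-densities with arbitrarily small $\ve$.
\end{proposition}
\begin{proof}
Let $\cL\subset\Lambda^bF^*$ be the saturated subsheaf of rank one that equals $f^*K$ over $Y^*$. It is a line bundle on $Y^\circ$. By our choice of $B$, there is a closed subvariety $\Delta\subset Y^\circ$ of codimension at least two, outside which $\cL$ is a subbundle and $f$ is a morphism to $B\setminus\Sing\cG$. Represent $f$ by homogeneous polynomials of a common degree $d$. They define a nonzero morphism $f^*H\to\cO(d)$ on $Y^\circ\setminus\Delta$, whose norm is bounded.

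In a foliation chart, the plaques that meet $\Delta$ in codimension at most one fill a set of measure zero. The same is then true of the leaves containing them. We can therefore choose a leaf $\Lambda$ that meets $\Delta$ in codimension at least two and contains a point $y\in Y^*\setminus\Delta$ with the following properties: $f(y)$ is good, the morphism $f^*H\to\cO(d)$ is nonzero at $y$, and $\dim(A_y\cap A_y^\perp)=a$. The connected manifold $\Lambda\setminus\Delta$ is mapped by $f$ into a single leaf $\Gamma$ of $\cG$.

Take $u$ from Proposition \ref{pluri}. If $b=0$, take instead $u=1$, $M=1$, $\ell=0$. The pull-back of $u$ gives a nonzero section $\tilde u$ of $\cL^M\otimes\cO(d\ell)$ on $\Lambda\setminus\Delta$. It extends to $\Lambda$ by Hartogs' theorem. The fibres of $Y^*\to B^*$ have bounded degree, hence bounded $\Theta^r$-volume. Integration along them yields
\begin{equation}\label{finite}
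\int_\Lambda|\tilde u|^{2/M}\Theta^p\le C\int_\Gamma|u|^{2/M}dV<\infty ,
\end{equation}
where $\cL$ has the norm induced from $\Lambda^bF^*$.

Let $A_y^0\subset F_y^*$ be the annihilator of $A_y$, so that $\cL_y=\Lambda^bA_y^0$. The bivector $\pi$ maps $A_y^0$ isomorphically onto $A_y^\perp$. Thus the skew form $\pi|_{A_y^0}$ has a kernel of dimension $a$. It follows that $b-a=2h$ is even, and that $\iota_\pi^h$ does not vanish on $\cL_y$.

Write locally $\tilde u=g\,\nu_0^M\otimes z_0^{d\ell}$, where $\nu_0$ generates $\cL$ and $z_0$ is a nonvanishing homogeneous coordinate. Formula (\ref{density}), with
$$\nu=\iota_\pi^h\nu_0,\qquad c=1/M,\qquad \ve=d\ell/M,\qquad\phi=\log\big(|z|^2/|z_0|^2\big),$$
defines a global nonzero form $\Xi$ on $\Lambda$. Since $\pi$ is a bivector field on the compact manifold $\PP^N$, we have $|\nu|\le C|\nu_0|$. So (\ref{finite}) gives $\int_\Lambda\Xi\wedge\Theta^{p-a}<\infty$. Finally, $d$ is fixed and $\ell/M$ is arbitrarily small.
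\end{proof}

\section{An obstruction to densities of small weight}\label{s6}
The leaves of $F$ may be incomplete near $S$. To integrate by parts, we cut them with linear subspaces that avoid $S$.

\begin{proposition}\label{nonexist}
Put $j=p-a$. If $j>m$ and $\dim S\le j-2$, then there is $\ve_0>0$ such that no leaf of $F$ carries an $(a,\ve)$-density with $\ve<\ve_0$.
\end{proposition}
\begin{proof}
Let $\Xi$ be an $(a,\ve)$-density on $\Lambda$. Where $g\ne0$, choose a branch of $w=g^c\nu$ and put
$$Dw=\partial w-\ve\,\partial\phi\wedge w,\qquad \Xi'=\ii^{(a+1)^2}e^{-\ve\phi}Dw\wedge\overline{Dw}.$$
Direct differentiation gives
\begin{equation}\label{bochner}
\partial\Xi=\ii^{a^2}e^{-\ve\phi}Dw\wedge\bar w,\qquad \ii\partial\db\,\Xi=\Xi'-\ve\,\Theta\wedge\Xi .
\end{equation}
In particular, $\Xi'$ is globally defined. The identities (\ref{bochner}) hold as identities of currents with locally integrable coefficients, also across $\{g=0\}$. Indeed, the first derivatives of $|g|^{2c}$ and its Levi form $c^2|g|^{2c-2}\ii\partial g\wedge\overline{\partial g}$ are locally integrable and agree with the distributional ones. The same statements hold on complex submanifolds of $\Lambda$.

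By Crofton's formula, $\Theta^{j-1}$ is an integral of the currents $[W]$, over the linear subspaces $W\subset\PP^N$ of codimension $j-1$, against a smooth positive measure. Almost every $W$ misses $S$ and is transverse to $\Lambda$. For such $W$, the slice $\Lambda_W=\Lambda\cap W$ has dimension $a+1$. It is complete, because $Y\cap W$ is a compact subset of $Y^\circ$ and $F$ is regular there. Moreover, $\int_{\Lambda_W}\Theta\wedge\Xi<\infty$ for almost every $W$.

On a component of such a slice, take compactly supported cut-off functions $\chi_R\nearrow1$ with $|d\chi_R|\le1/R$. Integration by parts in (\ref{bochner}) and the Cauchy--Schwarz inequality give
$$\int\chi_R^2\,\Xi'\le\ve\int\Theta\wedge\Xi+\frac CR\Big(\int\chi_R^2\,\Xi'\Big)^{1/2}\Big(\int\Theta\wedge\Xi\Big)^{1/2}.$$
Letting $R\to\infty$, summing over the components, and integrating over $W$, we obtain
\begin{equation}\label{gradient}
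\int_\Lambda\Xi'\wedge\Theta^{j-1}\le\ve\int_\Lambda\Xi\wedge\Theta^j .
\end{equation}

Next we claim that, for every smooth form $\beta$ of type $(j,j-1)$ on $\PP^N$,
\begin{equation}\label{stokes}
\int_\Lambda\db(\Xi\wedge\beta)=0 .
\end{equation}
At a given point, the translates of $\Theta$ by projective automorphisms take all positive values. Their $(j-1)$-st powers therefore span the forms of type $(j-1,j-1)$. By a partition of unity, $\beta$ is a finite sum of forms $\beta_l\wedge\Theta_l^{j-1}$, with $\beta_l$ smooth of type $(1,0)$ and $\Theta_l$ a translate of $\Theta$.

On a slice, $\Xi\wedge\beta_l$ and its differential $\db(\Xi\wedge\beta_l)$ are bounded by a constant times the density of $\Xi'+\Theta\wedge\Xi$. By (\ref{gradient}), this density has finite integral over $\Lambda_W$ and then over $W$. The same cut-off functions show that $\int_{\Lambda_W}\db(\Xi\wedge\beta_l)=0$ for almost every $W$. Crofton's formula for $\Theta_l$ now gives (\ref{stokes}).

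Finally, take the decomposition (\ref{decomp}). The form $\gamma$ restricts to zero on $\Lambda$. From (\ref{stokes}), the first identity in (\ref{bochner}), and (\ref{gradient}), we get
$$\int_\Lambda\Xi\wedge\Theta^j=\int_\Lambda\Xi\wedge\db\beta=-\int_\Lambda\db\Xi\wedge\beta\le C\sqrt{\ve}\int_\Lambda\Xi\wedge\Theta^j ,$$
where $C$ depends only on $p$ and $\sup|\beta|$. The integral is finite and positive, so $\ve\ge C^{-2}$.
\end{proof}

\section{The dimensions of the degeneracy loci}\label{s7}
\begin{theorem}\label{pairs}
Let $(Y,S)$ be a regular pair of rank $2m$, and let $a$ be the nullity of the symplectic form on the algebraic part of its foliation. Then $\dim S\ge m$. If $a<m$, then
$$\dim S\ge2m-1-a .$$
\end{theorem}
\begin{proof}
Let $a<m$, so that $j=2m-a>m$. If $\dim S\le j-2$, then Propositions \ref{exist} and \ref{nonexist} contradict each other. Hence $\dim S\ge2m-1-a\ge m$. If $a=m$, then $r=m$, and Proposition \ref{bott} gives $\dim S\ge m$.
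\end{proof}

\begin{theorem}\label{main}
Let $X$ be a Fano manifold with a holomorphic Poisson structure, or any polarized Poisson variety. Then (\ref{linear}) holds for every irreducible Poisson subvariety $X'\subset X$ and every $k\ge0$. In particular,
$$\dim D_{2k}\ge k+1\qquad\text{whenever}\quad2k<\dim X .$$
\end{theorem}
\begin{proof}
By Proposition \ref{ambient} we may assume that $X$ is polarized. There is nothing to prove if $X'\subset D_{2k}$. Otherwise, Proposition \ref{minimal} gives a regular pair $(Y,S)$ of rank $2m\ge2k+2$ with $S\subset X'\cap D_{2k}$. By Theorem \ref{pairs}, $\dim S\ge m\ge k+1$.
\end{proof}

\begin{corollary}\label{full}
Let $X$ be as in Theorem \ref{main}, and let $2k<\dim X$. Bondal's inequality (\ref{bondal}) holds for this $k$ in each of the following cases.
\begin{enumerate}
\item The rank of $\pi$ on $X$ takes no value $p$ with $2k<p\le4k$. This includes $k=0$.
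\item Some regular pair $(Y,S)$ in $X$, of rank greater than $2k$ and with $S\subset D_{2k}$, has $a=0$. This holds, for instance, if no algebraic curve tangent to the leaves passes through a very general point of $Y$.
\end{enumerate}
\end{corollary}
\begin{proof}
We may assume $D_{2k}\neq X$. In the first case, the pair given by Proposition \ref{minimal} has $2m\ge4k+2$, so $\dim S\ge m\ge2k+1$. In the second case, $\dim S\ge2m-1\ge2k+1$.
\end{proof}

\begin{example}
A hypothesis such as the homogeneous lift is necessary. A projective K3 surface with its symplectic structure has $D_0=\emptyset$. By Theorem \ref{main}, none of its homogeneous coordinate rings carries a graded Poisson bracket inducing that structure.
\end{example}

\subsection{A comparison with earlier results and methods}
If a leaf of dimension $2k$ exists, then trivially $\dim D_{2k}\ge2k$. The point of Theorem \ref{main} is that it assumes nothing about the existence of leaves of any dimension, and that it holds inside each Poisson subvariety. For example, the Zariski closure of any leaf of dimension $2m>0$ contains a subvariety of dimension $m$ on which the rank is smaller than $2m$. For the top loci treated in \cite{Po,GP,DPPT2}, those papers give the sharp value, and our general estimate does not improve it.

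Contracting powers of a K\"ahler class with $\pi$ was used for compact leaves in \cite{DPPT1}. The use of a small singular set in Proposition \ref{exact} follows Esteves and Kleiman \cite{EK}. The pairing of such a cohomological constraint with a closed positive current is taken from \cite{DPPT2}, which is the closest earlier work. Our densities serve as approximately closed currents. What we add is their construction for every regular pair, in dimension $p-a$, together with the constraint in all degrees above $m$.

Proposition \ref{bott} is Bott's argument \cite{Bt}, carried out on a fibre product. Lemma \ref{pole} combines the dimension count of transcendence theory \cite{Bm,Bs} with the cutting of singular loci by Angehrn and Siu \cite{AS}. The iteration in Proposition \ref{pluri} is modelled on \cite{Pa,BP}. Inequality (\ref{gradient}) is a leafwise version of Demailly's integrability estimate \cite{De2}.

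\section{Concluding remarks}
We have obtained a lower bound for all degeneracy loci of Poisson Fano manifolds that is linear in the rank and independent of the dimension. The homogeneous lift places every Poisson subvariety in a projective space carrying a bivector field, so the bound applies equally to singular varieties defined by graded Poisson algebras.

The gap between $k+1$ and $2k+1$ remains open. By Corollary \ref{full}, a counterexample to (\ref{bondal}) would have $k\ge1$. It would contain a regular pair of rank between $2k+2$ and $4k$ whose algebraic part is degenerate for the symplectic form. The natural models for such leaves are cotangent bundles, fibred by algebraic Lagrangian subvarieties over a transcendental base. Closing the gap along the present lines would require a better understanding of these models.

\end{document}
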